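\documentclass[a4paper,10pt]{article}
\usepackage{geometry}
\usepackage{amsmath,amsfonts,amsthm,amssymb,enumerate,hyperref}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}\numberwithin{theo}{section}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{defn}[theo]{Definition}
\newtheorem{rema}[theo]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\MM}{\mathbb M}
\newcommand{\QQ}{\mathbb Q}
\renewcommand{\P}{\mathcal P}
\newcommand{\G}{\mathcal G}
\newcommand{\X}{\mathcal X}
\newcommand{\CC}{\mathcal C}
\newcommand{\bz}{\mathbf z}
\newcommand{\by}{\mathbf y}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{Localization in mean and generic central limit theorems\\ for the travelling salesman in dimensions three and four}
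\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that in dimensions three and four the lengths of the shortest tour and of the Steiner minimal tree satisfy a central limit theorem, with volume order variance asymptotics, for almost every Poisson cluster process. This includes almost every arbitrarily small perturbation of the homogeneous Poisson process. For the Poisson process itself we reduce the central limit theorem to a first order statement, which remains open: the differentiability of the Beardwood--Halton--Hammersley constant under local displacements of the points. Both results follow from two general theorems on the Poisson space. The first gives asymptotic normality as soon as the conditional means of insertion costs, given the distant configuration, are asymptotically deterministic. The second shows that in dimensions $d\le4$ it is enough to check this for spatial averages, provided the functional responds quadratically to slow deformations of space. The restriction $d\le 4$ in the second theorem is sharp.
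\end{abstract}

\section{Introduction}

Let $\P$ be a stationary, possibly marked, Poisson process on $\R^d$, let $W_n$ be a cube of volume $n$, and let $F_n$ be a function of the points in $W_n$. If inserting a point changes $F_n$ by an amount of order one, then the Poincar\'e inequality gives $\Var F_n=O(n)$. What more must be known about $F_n$ to conclude that, with $N$ standard normal,
\begin{equation}\label{CLT}
\frac{\Var F_n}{n}\to\sigma^2\qquad\text{and}\qquad \frac{F_n-\E F_n}{\sqrt n}\stackrel{d}{\longrightarrow}\sigma N\ ?
\end{equation}

The classical test case is the length of the shortest tour through the points. Beardwood, Halton and Hammersley \cite{BHH} proved its law of large numbers in 1959, and the first order theory of this and related functionals, such as the length of the Steiner minimal tree, is well developed \cite{Steele,Yukich}. Central limit theorems came much later. Kesten and Lee \cite{KL} proved one for the minimal spanning tree, and Penrose and Yukich \cite{PY01} turned their method into the theory of stabilization; see also \cite{Trinh}. Second-order Poincar\'e inequalities \cite{LPS,LRPY} made this theory quantitative. Recently Trauthwein and Yukich \cite{TY} obtained Berry--Esseen bounds for sums of scores which are merely close in law to short-range scores, using a notion of localization from \cite{BYY}.

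All these criteria ask that scores or add-one costs be essentially local. For tours this is a statement about the stability of the optimizer of an NP-hard problem, and the central limit theorem appears among the open problems in \cite[Section 5]{Ch14}. Su \cite{Su} has now proved it for $d=2$ without studying the optimizer. In the plane, the cost $R^{d-1}$ of cutting out a cube of side $R$ has the same order as the fluctuations $R^{d/2}$ inside it, and an argument going back to Aizenman and Wehr \cite{AW} shows that the cut does not affect the fluctuations. When $d\ge3$ cutting is too expensive by a power of $R$. To our knowledge no central limit theorem for tours or Steiner trees was known in any dimension $d\ge 3$.

Two questions arise. How little localization does \eqref{CLT} really need? And can this little be verified for optimization problems beyond the plane?

We show that only \emph{conditional means} need to localize, and we verify this in dimensions three and four for generic input. Replace each Poisson point by an independent finite cluster of cities, and let $H_n$ be the length of the shortest tour, or of the Steiner minimal tree, through the clusters attached to $W_n$. Theorem \ref{thm:generic} states that \emph{for $d\le4$ and almost every cluster distribution, $H_n$ satisfies \eqref{CLT} with $\sigma^2>0$}. Clusters other than singletons may be as rare as one likes, with tails as thin as one likes.

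We do not settle the case where all clusters are singletons, which is a single point of the parameter space. For it we prove that \eqref{CLT} can fail only if the Beardwood--Halton--Hammersley constant is not differentiable there (Theorem \ref{thm:criterion}). For tours this would mean that asymptotically optimal solutions do not share the same local statistics (Corollary \ref{cor:tours}).

The argument has two general parts. The first, Theorem \ref{thm:mean}, holds in all dimensions. Insert a fixed finite configuration near $x$, and average the resulting change of $F_n$ over the Poisson points in a large cube around $x$, keeping the points outside fixed. If this conditional mean is asymptotically a constant, depending neither on the exterior nor on $x$, then \eqref{CLT} holds. We call this property \emph{localization in mean}. It does not require the insertion costs themselves to converge.

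The second part, Theorem \ref{thm:elastic}, deforms space instead of cutting it. A volume preserving flow can translate the bulk of a cube of side $R$ by a fixed vector while leaving the exterior in place. This preserves the law of $\P$. The strain is of order $1/R$, and the first order changes of length under the flow and its inverse cancel. The cost is therefore $R^{d-2}$, which is at most $R^{d/2}$ precisely when $d\le 4$. We deduce that the conditional means are locally translation invariant, so that they can be replaced by their spatial averages. Spatial averages are governed by the law of large numbers. They are deterministic wherever the limiting constant is differentiable, and by Rademacher's theorem this is so almost everywhere.

\section{Main results}

\noindent\textbf{Underlying space.} Let $d\ge2$. We write $Q_r(x)$ for the open axis-parallel cube of side $r$ centered at $x$, and put $Q_r:=Q_r(0)$ and $W_n:=Q_{n^{1/d}}$, $n\ge1$. The letter $C$ denotes finite constants which do not depend on $n$ and may change from line to line.

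\smallskip
\noindent\textbf{Marked Poisson processes.} Let $(\MM,\QQ)$ be a space of marks with $0<\QQ(\MM)<\infty$. A marked point is $z=(x,m)$, and $dz:=dx\,\QQ(dm)$. Let $\P$ be a Poisson process with intensity $dz$, and $\P_U$ its restriction to $U\times\MM$. Translations and other maps of $\R^d$ act on locations and leave marks unchanged. We put
\[
\G_{x,R}:=\sigma(\P_{\R^d\setminus Q_R(x)}).
\]

\smallskip
\noindent\textbf{Insertion costs.} Let $F_n=F_n(\P)$ be square integrable functionals which ignore points located outside $W_n$. For $\bz=(z_1,\dots,z_k)$ put
\[
\Delta_\bz F_n:=F_n(\P\cup\bz)-F_n(\P),\qquad
D^k_\bz F_n:=\sum_{\emptyset\ne J\subseteq\{1,\dots,k\}}(-1)^{k-|J|}\Delta_{\bz_J}F_n ,
\]
where $\bz_J=(z_j)_{j\in J}$. Thus $D^k$ is the usual difference operator of order $k$, and conversely $\Delta_\bz=\sum_{J\neq\emptyset}D^{|J|}_{\bz_J}$. Our moment condition is that for some $b\in L^4(\QQ)$,
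\begin{equation}\label{moment}
\|\Delta_\bz F_n\|_4\le b(m_1)+\dots+b(m_k)\qquad\text{for all } n,\ k,\ \bz .
\end{equation}

\subsection{Localization in mean}

For a jointly measurable family of random variables $Y=(Y_n(x,\bz))$, define the seminorm
\[
\|Y\|_{k,r}:=\limsup_{n\to\infty}\frac1n\int_{W_n}\int_{(Q_r\times\MM)^k}\E|Y_n(x,\bz)|\,d\bz\,dx .
\]
A \emph{cost function} is a measurable, symmetric, translation invariant function $\varphi$ of tuples $\bz$ with $|\varphi(\bz)|\le\sum_i b(m_i)$.

\begin{defn}\label{def:mean} (localization in mean and self-averaging)
The family $(F_n)$ \textbf{localizes in mean} if there is a cost function $\varphi$ such that for all $k$ and $r$,
\begin{equation}\label{LM}
\lim_{R\to\infty}\big\|\E[\Delta_{\bz+x}F_n\mid\G_{x,R}]-\varphi(\bz)\big\|_{k,r}=0 .
\end{equation}
It is \textbf{self-averaging} if there is a cost function $\varphi$ such that for all $k$ and $r$,
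\begin{equation}\label{SA}
\lim_{\Lambda\to\infty}\limsup_{R\to\infty}\Big\|\Lambda^{-d}\int_{Q_\Lambda}\E[\Delta_{\bz+x+a}F_n\mid\G_{x,R}]\,da-\varphi(\bz)\Big\|_{k,r}=0 .
\end{equation}
\end{defn}

\begin{theo}\label{thm:mean} (central limit theorem under localization in mean)
Let $(F_n)$ satisfy \eqref{moment} and localize in mean. Put $\varphi_k(\bz):=\sum_{J\ne\emptyset}(-1)^{k-|J|}\varphi(\bz_J)$. Then \eqref{CLT} holds with
\begin{equation}\label{sigma}
\sigma^2=\sum_{k\ge1}\frac1{k!}\int\varphi_k\big((0,m),z_2,\dots,z_k\big)^2\,\QQ(dm)\,dz_2\cdots dz_k<\infty .
\end{equation}
\end{theo}

\subsection{Elastic functionals}

Let $v$ be a smooth divergence-free vector field with compact support in $Q_1$. For a cube $B=Q_R(x)$, let $T_B$ be the time-one flow of $v((\cdot-x)/R)$. This map preserves Lebesgue measure, is the identity outside $B$, and moves points by at most $\|v\|_\infty$. In particular $T_B\P$ and $\P$ have the same conditional law given $\P_{B^c}$.

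\begin{defn}\label{def:elastic} (elasticity)
The family $(F_n)$ is \textbf{elastic} if for every such $v$ there is $K\in(0,\infty)$ such that
\begin{equation}\label{EL}
\lim_{R\to\infty}\ \sup_{n}\ \sup_{B=Q_R(x)\subseteq W_n}\PP\big(F_n(T_B\P)+F_n(T_B^{-1}\P)-2F_n(\P)>KR^{d-2}\big)=0 .
\end{equation}
\end{defn}

The bound is one-sided. For a minimization problem it can be checked by deforming an optimal solution along with the points.

\begin{theo}\label{thm:elastic} (self-averaging suffices in dimensions at most four)
Let $2\le d\le4$. If $(F_n)$ satisfies \eqref{moment} and is elastic and self-averaging, then it localizes in mean with the same cost function. In particular \eqref{CLT} holds.
\end{theo}

\subsection{The main results for tours and Steiner trees}\label{sec:main}

For a finite set $\X\subset\R^d$ of cities, let $L(\X)$ be either the length of the shortest closed tour through $\X$ or the length of its Steiner minimal tree. All results hold for both choices.

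Take $\MM:=\bigcup_{k\ge1}(\R^d)^k$, with Lebesgue measure $dm$ on each component. For a cluster $m=(y_1,\dots,y_k)$ put $|m|:=k+\max_i|y_i|$. A finite non-zero measure $\QQ$ on $\MM$ is \emph{admissible} if
\begin{equation}\label{adm}
\int|m|^p\,\QQ(dm)<\infty\ \text{ for all }p,\qquad \int|m|^2\sum_{i\ne j}|y_i-y_j|^{-1}\,\QQ(dm)<\infty .
\end{equation}
The marked point $(x,m)$ contributes the cities $x+y_1,\dots,x+y_k$. Write $\CC(\chi)$ for the set of cities of a marked configuration $\chi$, and put
\[
H_n:=L(\CC(\P_{W_n})),\qquad \beta(\QQ):=\lim_{n\to\infty}\frac{\E H_n}{n}.
\]
The limit exists by Lemma \ref{lem:LLN}. When $\QQ$ is the unit mass at the singleton $(0)$, the cities form a Poisson process of intensity one. We call this \emph{Poisson input}.

To give a meaning to `almost every', call a sequence $(h_i)$ of non-negative continuous functions on $\MM$ \emph{spanning} if each $h_i\,dm$ is admissible, the $h_i$ have no common zero, and their linear span is dense in $L^1(|m|^2dm)$. The tent functions with rational centers and radii are an example.

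\begin{theo}\label{thm:generic} (central limit theorem for almost every cluster process)
Let $2\le d\le4$. Let $\QQ_0$ be admissible, let $(h_i)$ be spanning, and let $\eps_i>0$ be any numbers such that $\sum_i\eps_ih_i\,dm$ is admissible. For $s\in\prod_i(0,\eps_i)$ put
\[
\QQ_s:=\QQ_0+\sum_i s_ih_i\,dm .
\]
Then for almost every $s$, with respect to the product of the uniform distributions, the functionals $H_n$ with mark measure $\QQ_s$ satisfy \eqref{CLT} with $\sigma^2\in(0,\infty)$.
\end{theo}

The parameter $s$ is fixed as $n\to\infty$. One may take $\QQ_0$ to be Poisson input, and the $\eps_i$ may be arbitrarily small and decay arbitrarily fast.

Theorem \ref{thm:generic} follows from a criterion for individual distributions. Call $\QQ$ \emph{rich} if on every ball of every $(\R^d)^k$ it dominates a positive multiple of Lebesgue measure. Poisson input is not rich, and we perturb it by moving the points instead. Given $k\ge2$ and $\gamma\in C_c^\infty((\R^d)^{k-1};\R^d)$, put for $y\in\P$
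\begin{equation}\label{displ}
\delta_y:=\sum_{(y_2,\dots,y_k)}\gamma(y_2-y,\dots,y_k-y),\qquad
\beta_\gamma(t):=\lim_{n\to\infty}\frac1n\,\E L\big(\{y+t\delta_y:y\in\P_{W_n}\}\big),
\end{equation}
where the sum runs over tuples of distinct points of $\P\setminus\{y\}$.

\begin{theo}\label{thm:criterion} (differentiability of the limiting constant implies asymptotic normality)
Let $2\le d\le 4$ and assume one of the following.
\begin{enumerate}[(a)]
\item $\QQ$ is admissible and rich, and $t\mapsto\beta(\QQ+th\,dm)$ is differentiable at $0$ for every $k$ and every $h\in C_c^\infty((\R^d)^k)$ with integral zero.
\item The input is Poisson, and $\beta_\gamma$ is differentiable at $0$ for every $k$ and $\gamma$.
\end{enumerate}
Then $(H_n)$ localizes in mean and satisfies \eqref{CLT} with $\sigma^2\in(0,\infty)$.
\end{theo}

For tours, hypothesis (b) follows from a statement about undisplaced points only. Given a tour $\pi$ and a city $y$, let $e_y(\pi)$ be the sum of the two unit vectors pointing from the neighbors of $y$ to $y$, or zero if there is only one city. A sequence of random tours $\pi_n$ of $\P_{W_n}$ is \emph{asymptotically optimal} if its expected length is $\E H_n+o(n)$.

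\begin{coro}\label{cor:tours} (uniqueness of local statistics implies asymptotic normality)
Let $2\le d\le 4$ and let $H_n$ be the tour length on Poisson input. Suppose that for every $k$ and $\gamma$ the averages $n^{-1}\E\sum_{y\in\P_{W_n}}\delta_y\cdot e_y(\pi_n)$ converge to a limit which is the same for all asymptotically optimal sequences. Then \eqref{CLT} holds with $\sigma^2\in(0,\infty)$.
\end{coro}

The hypothesis concerns only averages. Two nearly optimal tours are allowed to differ in a positive proportion of their edges.

\subsection{Comparison with the literature}

\begin{enumerate}[(i)]
\item The results of \cite{TY} give optimal rates, but require scores which localize at a sufficiently fast speed. Theorem \ref{thm:mean} gives no rate and requires no scores. The criteria of \cite{PY01,Trinh,LRPY} rest on convergence of the add-one costs as the window grows. If the insertion costs converge in the seminorms above to a translation covariant limit, then \eqref{LM} follows from the triviality of the tail $\sigma$-field of $\P$.

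\item The closest earlier work is \cite{Su}, which treats tours, matchings and the Held--Karp bound in the plane, for Poisson and binomial input and with no genericity assumption. Our Lemma \ref{lem:scale} and the Gaussian tail argument in Proposition \ref{prop:deform} adapt the multiscale variance bound of \cite{Su}, which builds on \cite{AW,Ch18}. We apply them to the second difference along a deformation instead of the error made by cutting.

\item That a continuous symmetry raises the critical dimension from two to four is known for random field spin systems \cite{AW,DHP}, where the symmetry rotates the spins. Here it is the translation invariance of Euclidean length, and it acts on the disorder. Pairing a slow translation with its inverse is a device from proofs of the Mermin--Wagner theorem for particle systems \cite{FP}.

\item The passage from differentiability of a thermodynamic limit to convergence of spatial averages, and its use for generic interactions, is classical in statistical mechanics \cite{Israel}. The patching arguments of Section \ref{sec:det} are of a standard kind \cite{Steele,Yukich}.
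\end{enumerate}

\subsection{Sharpness and limitations}

\begin{enumerate}[(i)]
\item (Dimension) Theorem \ref{thm:elastic} is false for every $d\ge5$. For unmarked input let $Z_n:=\sum_{x\in\P_{W_n}}e^{\mathrm i u\cdot x}$, with $u\neq0$ fixed, and let $F_n:=|Z_n-\E Z_n|$. Then \eqref{moment} holds with $b=1$. The second difference in \eqref{EL} has $L^2$ norm $O(R^{d/2})=o(R^{d-2})$, so $(F_n)$ is elastic. Inserting $x_1,\dots,x_k$ costs $\sum_j\cos(u\cdot x_j-\arg(Z_n-\E Z_n))$ up to a vanishing error, so \eqref{SA} holds with $\varphi=0$. But $F_n/\sqrt n$ converges in law to the modulus of a complex Gaussian.

\item (Self-averaging) This hypothesis cannot be dropped in any dimension. For unmarked input of intensity one, $F_n=|\#\P_{W_n}-n|$ satisfies \eqref{moment} and \eqref{EL} and has a non-Gaussian limit.

\item (What remains open) We do not verify hypothesis (b) of Theorem \ref{thm:criterion}, and Theorem \ref{thm:generic} does not identify an explicit good parameter $s$. We obtain no rates of convergence, and no result for tours when $d\ge5$.
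\end{enumerate}

\section{Proof of Theorem \ref{thm:mean}}

We use the chaos expansion \cite[Chapter 18]{LP}. A square integrable Poisson functional $G$ satisfies
\begin{equation}\label{chaos}
G-\E G=\sum_{k\ge1}\frac1{k!}I_k(\E D^kG),\qquad \Var G=\sum_{k\ge1}\frac1{k!}\int(\E D^k_\bz G)^2\,d\bz\le\int\E(D_zG)^2\,dz ,
\end{equation}
where $I_k$ is the multiple Wiener--It\^o integral. The expansion of $\E[G\mid\P_U]$ is obtained by restricting the kernels to tuples located in $U$. Put $f_{n,k}:=\E D^kF_n$. Applying the isometry in \eqref{chaos} to $D_zF_n$ and using \eqref{moment} gives
\begin{equation}\label{energy}
\sum_{k\ge1}\frac{k}{k!}\int f_{n,k}^2=\int\E(D_zF_n)^2\,dz\le Cn .
\end{equation}
For $R>r$ define
\[
e_j(r,R):=\limsup_{n\to\infty}\frac1n\int_{W_n}\int_{(Q_r\times\MM)^j}\E\big(\E[D^j_{\bz+x}F_n\mid\G_{x,R}]-\varphi_j(\bz)\big)^2\,d\bz\,dx .
\]
By \eqref{LM} the corresponding first moment tends to zero as $R\to\infty$, and by \eqref{moment} the fourth moment is bounded. Hence H\"older's inequality gives
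\begin{equation}\label{ej}
\lim_{R\to\infty}e_j(r,R)=0\qquad\text{for all } j \text{ and } r.
\end{equation}
In this section $\diam\bz$ is the diameter of the locations of $\bz$ in the maximum norm. We shall use twice that each $x_1\in W_n$ lies in $Q_1(x)$ for a set of $x\in W_n$ of volume at least $2^{-d}$.

\medskip
\noindent\textbf{Step 1.} We show that spread out tuples are negligible, namely that for each $k$
\begin{equation}\label{tight}
\lim_{r\to\infty}\limsup_{n\to\infty}\frac1n\int\one(\diam\bz>r)f_{n,k}(\bz)^2\,d\bz=0 .
\end{equation}
Given $\eps>0$, use \eqref{ej} to choose $1=r_0<r_1<\dots<r_k$ with $e_j(r_i,r_{i+1})\le\eps$ for all $i<k$ and $j\le k$. Suppose that $\diam\bz>r_k$ and $x_1\in Q_1(x)$. One of the $k$ shells $Q_{r_{i+1}}(x)\setminus Q_{r_i}(x)$ contains no point of $\bz$. So $\bz$ splits into $j$ points $\bz'$ in $Q_{r_i}(x)$ and $k-j$ points $\bz''$ outside $Q_{r_{i+1}}(x)$, where $1\le j<k$.

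For fixed $\bz'$, the function $\bz''\mapsto f_{n,k}(\bz',\bz'')$ on tuples outside $Q_{r_{i+1}}(x)$ is the kernel of order $k-j$ of $\E[D^j_{\bz'}F_n\mid\G_{x,r_{i+1}}]$. By \eqref{chaos} its squared norm is at most
\[
(k-j)!\,\Var\E[D^j_{\bz'}F_n\mid\G_{x,r_{i+1}}]\le(k-j)!\,\E\big(\E[D^j_{\bz'}F_n\mid\G_{x,r_{i+1}}]-\varphi_j(\bz')\big)^2 .
\]
Integrate over $\bz'$ and $x$, and sum over $i$, $j$ and the choice of the $j$ points. For $r\ge r_k$ the upper limit in \eqref{tight} is then at most $2^d\sum_{i,j}\binom kj(k-j)!\,\eps\le 2^dk^2k!\,\eps$. This proves \eqref{tight}.

\medskip
\noindent\textbf{Step 2.} If $\diam\bz\le r$ and $x_1\in Q_1(x)$, then $\bz$ is located in $Q_{2r+1}(x)$. By Jensen's inequality and \eqref{ej},
\begin{equation}\label{local}
\limsup_{n\to\infty}\frac1n\int_{(W_n\times\MM)^k}\one(\diam\bz\le r)(f_{n,k}-\varphi_k)^2\,d\bz\le2^d\lim_{R\to\infty}e_k(2r+1,R)=0 .
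\end{equation}
By \eqref{tight}, \eqref{local} and translation invariance, $n^{-1}\int f_{n,k}^2$ converges to the $k$th integral in \eqref{sigma}. By \eqref{energy} the chaoses of order greater than $k_0$ contribute at most $Cn/k_0$ to the variance. Thus $n^{-1}\Var F_n\to\sigma^2<\infty$.

\medskip
\noindent\textbf{Step 3.} For $u\in\Z^d$ put
\[
\xi_u:=\sum_{k\le k_0}\frac1{k!}I_k\big(\varphi_k\,\one(\diam\bz\le r)\,\one(x_1\in Q_1(u))\big),\qquad U_n:=\sum_{u\in\Z^d\cap W_n}\xi_u .
\]
The field $(\xi_u)$ is stationary, centered and square integrable, and has finite range of dependence. By the classical central limit theorem for such fields, $U_n/\sqrt n$ has a centered, possibly degenerate, Gaussian limit, and its variance converges to that of the limit. Tuples within distance $r+1$ of $\partial W_n$ contribute $o(n)$ to $\Var U_n$. Hence \eqref{energy}, \eqref{tight} and \eqref{local} show that $\limsup_n n^{-1}\Var(F_n-U_n)$ is arbitrarily small if first $k_0$ and then $r$ is large. This gives \eqref{CLT}. \qed

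\section{Proof of Theorem \ref{thm:elastic}}

We first find a scale at which $F_n$ is almost additive. At that scale the second difference in \eqref{EL} is almost Gaussian. A Gaussian variable which is bounded above is degenerate, and so $F_n$ is almost invariant under the deformation.

Let $R_0<R_1<\dots<R_J$ be scales, each an integer multiple of the previous one. The \emph{cubes of level $i$} are the cells of the grid $R_i\Z^d$. The \emph{children} of such a cube $B$ are the cubes $A\subset B$ of level $i-1$. Put
\[
X_B:=F_n-\E[F_n\mid\P_{B^c}],\qquad Y_A:=\E[X_B\mid\P_{B^c},\P_A].
\]

\begin{lemm}\label{lem:scale} (almost additivity at some scale)
Assume \eqref{moment}. There is a constant $C$, independent of $J$ and the scales, with the following properties. At every level, $\sum_B\E X_B^2\le Cn$. For every $n$ there is a level $i\in\{1,\dots,J\}$ at which
\begin{equation}\label{good}
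\sum_{B}\E\Big(X_B-\sum_{A\text{ child of }B}Y_A\Big)^2\le\frac{Cn}{J}.
\end{equation}
Moreover, $\E Y_A^4$ has a bound which depends on the side of $A$, but not on $B$ or $n$.
\end{lemm}

\begin{proof}
The chaos expansion of $X_B$ retains the tuples which meet $B$. That of $Y_A$ retains the tuples which meet $A$ and no other child of $B$. Let $\nu_i(\bz)\le k$ be the number of cubes of level $i$ met by $\bz=(z_1,\dots,z_k)$. Then by \eqref{energy},
\[
V_i:=\sum_{B\text{ of level }i}\E X_B^2=\sum_k\frac1{k!}\int\nu_i\,f_{n,k}^2\le Cn .
\]
The number of cubes of level $i$ in which $\bz$ meets at least two children is at most $\nu_{i-1}(\bz)-\nu_i(\bz)$. So the left side of \eqref{good} is at most $V_{i-1}-V_i$. These $J$ differences sum to at most $Cn$, which proves \eqref{good} for some $i$.

Finally, $Y_A$ is a conditional expectation of $F_n-\E[F_n\mid\P_{A^c}]$, so $\|Y_A\|_4\le2\|F_n(\P)-F_n(\P_{A^c})\|_4$. The law of $\P_{A^c}$ is that of $\P$ conditioned on $\P_A=\emptyset$. Therefore \eqref{moment} gives
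\[
\E|F_n(\P)-F_n(\P_{A^c})|^4\le e^{|A|\QQ(\MM)}\,\E\Big(\sum_{(x,m)\in\P_A}b(m)\Big)^4<\infty .\qedhere
\]
\end{proof}

We also need a standard bound from Stein's method \cite[Section 3.2]{Ross}. Let $\xi_A$ be finitely many centered random variables having a dependency graph of degree at most $5^d$, and let their sum have variance $s^2>0$. Then, in the Wasserstein distance,
\begin{equation}\label{stein}
\mathbf d_W\Big(\frac1s\sum_A\xi_A,\ N\Big)\le\frac{C}{s^3}\sum_A\E|\xi_A|^3+\frac{C}{s^2}\Big(\sum_A\E\xi_A^4\Big)^{1/2},
\end{equation}
where $C$ depends only on $d$.

\begin{prop}\label{prop:deform} (invariance under slow deformations)
Let $d\le4$, and let $(F_n)$ satisfy \eqref{moment} and be elastic. Fix $v$, $\eps>0$ and $R_0\ge1+2\|v\|_\infty$. There are scales $R_1<\dots<R_J$ above $R_0$ such that for every $n$, at some level $i\in\{1,\dots,J\}$,
\[
\sum_{B\subseteq W_n}\E(F_n\circ T_B-F_n)^2\le C\eps n .
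\]
The constant $C$ does not depend on $v$, $\eps$ or $R_0$.
\end{prop}

\begin{proof}
Take $K$ from \eqref{EL} and put $p:=\PP(N>1+(K+1)/\eps)>0$. Choose $J\ge1$ so large that $(pJ)^{-1/2}\le\eps^2$. The scales will be chosen in Step 1. Let $i$ be the level given by Lemma \ref{lem:scale} and write $R=R_i$. For a cube $B\subseteq W_n$ of this level write $T=T_B$, and put
\[
S_B:=F_n\circ T+F_n\circ T^{-1}-2F_n=X_B\circ T+X_B\circ T^{-1}-2X_B,
\]
\[
Z_B:=R^{-d/2}\sum_{A\text{ child of }B}\big(Y_A\circ T+Y_A\circ T^{-1}-2Y_A\big).
\]
Since $T$ preserves the law of $\P$, \eqref{good} gives
\begin{equation}\label{SZ}
\sum_BR^d\,\E(Z_B-R^{-d/2}S_B)^2\le Cn/J .
\end{equation}

\noindent\textbf{Step 1.} Condition on $\P_{B^c}$. The summands of $Z_B$ are then centered. The summand indexed by $A$ depends only on points within distance $\|v\|_\infty<R_0/2$ of $A$, so \eqref{stein} applies. Let $s_B^2$ be the conditional variance of $Z_B$. Let $w_B$ be the Wasserstein distance between $N$ and the conditional law of $Z_B/s_B$. There are at most $R^d$ summands, so the fourth moment bound in Lemma \ref{lem:scale} yields
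\[
\E[w_B\one(s_B\ge\eps)]\le C(R_{i-1},\eps)\,R^{-d/2}.
\]
We choose the scales recursively, independently of $n$, taking each $R_i$ so large that both this bound and the supremum in \eqref{EL} are at most $1/J$.

Apply the Wasserstein bound to the $1$-Lipschitz function which rises from $0$ to $1$ on the interval $[(K+1)/\eps,\,1+(K+1)/\eps]$. This gives
\[
p\,\PP(s_B\ge\eps)\le\PP(Z_B>K+1)+\frac1J\le\PP(S_B>KR^{d/2})+\E(Z_B-R^{-d/2}S_B)^2+\frac1J .
\]
Since $d\le4$ we have $R^{d/2}\ge R^{d-2}$, so the first term on the right is at most $1/J$. This is the only place where the upper bound on $d$ is used. Together with \eqref{SZ} we obtain
\begin{equation}\label{rare}
\sum_BR^d\,\PP(s_B\ge\eps)\le\frac{Cn}{pJ}.
\end{equation}

\noindent\textbf{Step 2.} Given $\P_{B^c}$, the sum $\sum_AY_A$ is an orthogonal projection of $X_B$. By the Poincar\'e inequality in \eqref{chaos}, applied conditionally,
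\[
s_B^2\le16R^{-d}\,\E[X_B^2\mid\P_{B^c}]\le16R^{-d}\int_{B\times\MM}\E[(D_zF_n)^2\mid\P_{B^c}]\,dz .
\]
Thus $\E s_B^4\le C$ by \eqref{moment}, and $\E Z_B^2=\E s_B^2\le\eps^2+C\,\PP(s_B\ge\eps)^{1/2}$. By \eqref{SZ}, \eqref{rare}, the Cauchy--Schwarz inequality and the choice of $J$, it follows that $\sum_B\E S_B^2\le C\eps^2n$.

Finally, because $T$ preserves the law of $\P$,
\[
\E(F_n\circ T-F_n)^2=2\E X_B^2-2\E[X_B\cdot (X_B\circ T)]=-\E[X_BS_B].
\]
Sum over $B$, and use the Cauchy--Schwarz inequality and $\sum_B\E X_B^2\le Cn$.
\end{proof}

\begin{lemm}\label{lem:shift} (translation invariance of mean insertion costs)
Let $2\le d\le4$, and let $(F_n)$ satisfy \eqref{moment} and be elastic. For all $a\in\R^d$, $k$ and $r$,
\[
\lim_{R\to\infty}\big\|\E[\Delta_{\bz+x+a}F_n-\Delta_{\bz+x}F_n\mid\G_{x,R}]\big\|_{k,r}=0 .
\]
\end{lemm}

\begin{proof}
It suffices to prove this with $D^k$ in place of $\Delta$. Fix $\theta\in(0,1/2)$ and $\chi\in C_c^\infty(Q_1)$ equal to one on $Q_{1-\theta}$. The vector field
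\[
v_i(x):=\frac1{d-1}\sum_j\partial_j\big(\chi(x)(a_ix_j-a_jx_i)\big)
\]
is divergence-free by antisymmetry, and it equals $a$ on $Q_{1-\theta}$. Apply Proposition \ref{prop:deform} to $v$, with $R_0$ so large that $\theta R_0>r+2|a|$.

Let $B\subseteq W_n$ be a cube of the selected level. Given $\P_{B^c}$, the kernel of order $k$ of $F_n\circ T_B-F_n$ is $\E[D^k_{T_B\bz}F_n-D^k_\bz F_n\mid\P_{B^c}]$. So \eqref{chaos} gives
\[
\int_{(B\times\MM)^k}\E\big(\E[D^k_{T_B\bz}F_n-D^k_\bz F_n\mid\P_{B^c}]\big)^2\,d\bz\le k!\,\E(F_n\circ T_B-F_n)^2 .
\]
Let $B'$ be the concentric cube whose side is smaller by the factor $1-2\theta$. If $x\in B'$ and $\bz$ is located in $Q_r$, then $T_B(\bz+x)=\bz+x+a$. If also $R\ge2R_J$, then $Q_R(x)\supseteq B$, so $\G_{x,R}\subseteq\sigma(\P_{B^c})$. By Jensen's inequality and Fubini's theorem,
\[
\sum_B\int_{B'}\int_{(Q_r\times\MM)^k}\E\big(\E[D^k_{\bz+x+a}F_n-D^k_{\bz+x}F_n\mid\G_{x,R}]\big)^2\,d\bz\,dx\le Cr^dk!\,\eps n .
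\]
The part of $W_n$ not covered by the cubes $B'$ has volume at most $2d\theta n+o(n)$, and there we use \eqref{moment}. Hence for $R\ge 2R_J$ the seminorm is at most $C(k,r)(\sqrt\eps+\theta)$. Both $\eps$ and $\theta$ are arbitrary.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:elastic}]
By the triangle inequality and Fatou's lemma for bounded integrands, the seminorm in \eqref{LM} is at most the seminorm in \eqref{SA} plus
\[
\Lambda^{-d}\int_{Q_\Lambda}\big\|\E[\Delta_{\bz+x+a}F_n-\Delta_{\bz+x}F_n\mid\G_{x,R}]\big\|_{k,r}\,da .
\]
For fixed $\Lambda$ this tends to zero as $R\to\infty$, by Lemma \ref{lem:shift} and bounded convergence. Now let $\Lambda\to\infty$.
\end{proof}

\section{Tours and Steiner trees}

We check the three hypotheses of Theorem \ref{thm:elastic} for $H_n$. The moment condition and elasticity hold for every admissible $\QQ$. Differentiability is needed only for self-averaging. Throughout, $\alpha:=1-1/d$.

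\subsection{Deterministic estimates}\label{sec:det}

A \emph{network} on $\X$ is a finite connected multigraph in $\R^d$ whose vertex set contains $\X$ and whose edges are segments. In the case of tours we also require all degrees to be even. By Euler's theorem and the triangle inequality, in both cases $L(\X)$ is the minimal length $|\Gamma|$ of a network $\Gamma$ on $\X$. We put $L(\emptyset)=0$. The functional $L$ is monotone under inclusion, and for non-empty sets
\begin{equation}\label{basic}
L(\X\cup\X')\le L(\X)+L(\X')+2\dist(\X,\X'),\qquad L(\X)\le C\diam(\X)(\#\X)^\alpha .
\end{equation}
The second bound is due to Few \cite{Few}. The first shows that moving one city by a distance $t$ changes $L$ by at most $2t$.

\begin{lemm}\label{lem:cut} (local length and cutting)
Let $\Gamma$ be an optimal network on $\X$, let $x\in\R^d$ and $\ell>0$, and put $\nu(s):=\#(\X\cap Q_s(x))$.
\begin{enumerate}[(i)]
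\item The length of $\Gamma$ inside $Q_\ell(x)$ is at most $C\ell(\nu(2\ell)+1)^\alpha$.
\item For $\theta\in(0,1]$,
\[
L(\X\cap Q_\ell(x))+L(\X\setminus Q_{(1+\theta)\ell}(x))\le L(\X)+C\ell\,\theta^{-1}(\nu(4\ell)+1)^{\alpha^2}.
\]
\end{enumerate}
\end{lemm}

\begin{proof}
Let $\lambda(s)$ be the length of $\Gamma$ inside $Q_s(x)$. For almost every $s$, the boundary of this cube contains no vertex and is crossed a finite number $k(s)$ of times. Let $\Sigma$ be the set of crossing points. By the coarea inequality, $\int_s^{s'}k\le2(\lambda(s')-\lambda(s))$.

Cut $\Gamma$ at $\Sigma$ into an inner and an outer part. If $\Sigma\neq\emptyset$, every component of either part meets $\Sigma$, so adding a tour of $\Sigma$ makes that part connected. In the case of tours the vertices of odd degree lie in $\Sigma$ and are even in number, and we also add a matching of them along the tour of $\Sigma$. By \eqref{basic}, for almost every $s\in(\ell,2\ell)$,
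\begin{equation}\label{patch}
\begin{aligned}
L\big((\X\cap Q_s(x))\cup\Sigma\big)&\le\lambda(s)+C\ell k(s)^\alpha,\\
L\big((\X\setminus Q_s(x))\cup\Sigma\big)&\le L(\X)-\lambda(s)+C\ell k(s)^\alpha .
\end{aligned}
\end{equation}
These bounds also hold if $\Sigma=\emptyset$, since then $\Gamma$ lies on one side of the boundary.

(i) The sum of the left sides of \eqref{patch} is at least $L(\X)$. Bound the first by \eqref{basic} and the second by \eqref{patch}. This gives $\lambda(s)\le C_0\ell(k(s)+\nu(2\ell))^\alpha$ for a constant $C_0$. Put
\[
w(s):=\frac1{C_0\ell}\Big(\lambda(\ell)+\frac12\int_\ell^sk\Big)\le\frac{\lambda(s)}{C_0\ell}.
\]
Then $w^{1/\alpha}\le2C_0\ell w'+\nu(2\ell)$ almost everywhere on $(\ell,2\ell)$. If $w(\ell)^{1/\alpha}\le2\nu(2\ell)$, we are done. Otherwise $w'w^{-1/\alpha}\ge(4C_0\ell)^{-1}$ on this interval. As $1/\alpha>1$, integration gives $w(\ell)^{1-1/\alpha}\ge(1/\alpha-1)/(4C_0)$, that is $w(\ell)\le C$.

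(ii) By (i) with $2\ell$ in place of $\ell$, there is an $s\in(\ell,(1+\theta)\ell)$ at which \eqref{patch} holds and $k(s)\le C\theta^{-1}(\nu(4\ell)+1)^\alpha$. Add the two lines of \eqref{patch} and use monotonicity.
\end{proof}

Next let $u:\R^d\to\R^d$ be Lipschitz. Let $\tau$ be the unit tangent of an optimal network $\Gamma$ on $\X$, and $u'$ the derivative of $u$ along $\tau$. Mapping $\Gamma$ by $\mathrm{id}+tu$ and straightening the edges gives a network on $(\mathrm{id}+tu)\X$. Since $|\tau+q|\le1+\tau\cdot q+|q|^2/2$ for every vector $q$, we get for all real $t$
\begin{equation}\label{second}
L((\mathrm{id}+tu)\X)\le L(\X)+t\int_\Gamma\tau\cdot u'+\frac{t^2}2\int_\Gamma|u'|^2 .
\end{equation}
To move cities individually, let $\rho_y$ be the minimum of $1$ and the distance, in the maximum norm, from $y\in\X$ to the other cities. Given vectors $(\delta_y)_{y\in\X}$, put
\[
u_\delta:=\sum_{y\in\X}\delta_y\big(1-2\|\cdot-y\|_\infty/\rho_y\big)_+ .
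\]
Then $u_\delta(y)=\delta_y$. The cubes $Q_{\rho_y}(y)$ are disjoint, and by Lemma \ref{lem:cut}(i) each contains a length at most $C\rho_y$ of $\Gamma$. Hence
\begin{equation}\label{bumps}
\int_\Gamma|u_\delta'|\le C\sum_y|\delta_y|,\qquad\int_\Gamma|u_\delta'|^2\le C\sum_y\frac{|\delta_y|^2}{\rho_y}.
\end{equation}

\subsection{Moments, the limiting constant and elasticity}

Let $\QQ$ be admissible, and fix $m_0$ such that $\MM_0:=\{|m|\le m_0\}$ has positive measure. For $x\in W_n$ let $\varrho(x)$ be the distance from $x$ to $\CC(\P_{W_n})$, or $\diam W_n$ if there are no cities.

For $s\le\diam W_n$, the probability that no point of $\P_{W_n}$ with mark in $\MM_0$ lies within distance $s$ of $x$ is at most $e^{-s^d/C}$. The event that there is no such point at all has probability $e^{-n\QQ(\MM_0)}$, and on it $\varrho(x)\le\diam W_n+\sum_{\P_{W_n}}|m|$. So all moments of $\varrho(x)$ are bounded uniformly in $x$ and $n$. The same argument gives the following fact, for $\ell\ge1$ and $Q_{5\ell}(x)\subseteq W_n$:
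\begin{equation}\label{far}
\big\|\dist\big(x,\ \CC(\P_{W_n\setminus Q_\ell(x)})\setminus Q_{2\ell}(x)\big)\big\|_p\le C_p\,\ell .
\end{equation}
Here, if the set is empty, we read the distance as $\diam W_n+\sum_{\P_{W_n}}|m|$, which bounds the distance from $x$ to every city.

Join each inserted city to the location of its cluster, and that location to the nearest city, by double edges. For $\bz$ located in $W_n$ this gives
\begin{equation}\label{insert}
0\le\Delta_\bz H_n\le2\sum_i\big(|m_i|^2+\varrho(x_i)\big).
\end{equation}
Thus $(H_n)$ satisfies \eqref{moment} with $b(m)=C|m|^2$.

\begin{lemm}\label{lem:LLN} (the limiting constant)
Let $\Xi$ be a stationary point process with marks in $\MM$ and finite range of dependence, such that $\sum_{(x,m)\in\Xi_{Q_1}}|m|$ has finite moments of all orders. Then $\Lambda^{-d}L(\CC(\Xi_{Q_\Lambda}))$ converges in $L^1$ to a constant as $\Lambda\to\infty$. Moreover, if admissible measures $\QQ_1$ and $\QQ_2$ both dominate an admissible $\QQ_0$, then
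\begin{equation}\label{lip}
|\beta(\QQ_1)-\beta(\QQ_2)|\le C(\QQ_0)\int|m|^2\,d|\QQ_1-\QQ_2| .
\end{equation}
\end{lemm}

\begin{proof}
Put $a_\ell:=\ell^{-d}\E L(\CC(\Xi_{Q_\ell}))$ for $\ell\ge 1$. Cover $Q_\Lambda$ by $\lceil\Lambda/\ell\rceil^d$ cubes of side $\ell$. Solve the problem separately for the points of each cube, join each solution to the center of its cube, and join neighboring centers. The connections have expected cost $O(\ell)$ per cube, because the largest $|m|$ in a cube has $L^d$ norm $O(\ell)$. By the law of large numbers,
\[
\E\big(\Lambda^{-d}L(\CC(\Xi_{Q_\Lambda}))-a_\ell-C\ell^{1-d}\big)_+\to0 .
\]
It follows that $\limsup a_\Lambda\le\liminf a_\ell$, so the means converge. The same display then gives convergence in $L^1$.

For \eqref{lip}, comparing both measures with their minimum, we may assume $\QQ_1\le\QQ_2$. Couple the three Poisson processes by inclusion. Attach each additional cluster to the nearest city of the $\QQ_0$-process, as in \eqref{insert}. The event that this process has no point in $W_n$ contributes $o(n)$.
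\end{proof}

\begin{lemm}\label{lem:elastic} (elasticity of tours and Steiner trees)
For every admissible $\QQ$, the family $(H_n)$ is elastic.
\end{lemm}

\begin{proof}
Let $B=Q_R(x)\subseteq W_n$ with $R\ge 1$, and put $w_\pm:=T_B^{\pm1}-\mathrm{id}$. If $\phi_t$ is the flow of $v$, then $T_B^{\pm1}=x+R\phi_{\pm1/R}((\cdot-x)/R)$. In the $C^1$ norm, $\phi_t-\mathrm{id}=O(t)$ and $\phi_t+\phi_{-t}-2\,\mathrm{id}=O(t^2)$. Hence
\[
\|\nabla w_\pm\|_\infty\le C/R,\qquad\|\nabla(w_++w_-)\|_\infty\le C/R^2 .
\]
Almost surely each city $y$ comes from exactly one marked point $(x_y,m_y)$. Under $T_B^{\pm1}$ it moves by $w_\pm(x_y)=w_\pm(y)+\delta_y^\pm$, where
\[
|\delta_y^\pm|\le C|m_y|/R,\qquad|\delta_y^++\delta_y^-|\le C|m_y|/R^2 ,
\]
and $\delta^\pm_y=0$ unless $y$ or $x_y$ lies in $B$. Apply \eqref{second} with $t=1$ to $u=w_++u_{\delta^+}$ and to $u=w_-+u_{\delta^-}$, and add the results. By \eqref{bumps} and Lemma \ref{lem:cut}(i), the second difference in \eqref{EL} is at most
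\[
\frac C{R^2}\Big(R\big(\#(\CC(\P)\cap Q_{2R}(x))+1\big)^\alpha+\sum_{y\in B}\frac{|m_y|^2}{\rho_y}+\sum_{y:\,x_y\in B}\frac{|m_y|^2}{\rho_y}\Big).
\]
Here we let $y$ run over all of $\CC(\P)$ and compute $\rho_y$ in $\CC(\P)$, which only increases the bound. Its law then depends on neither $n$ nor $x$.

We have $\rho_y^{-1}\le1+C\sum_{y'\ne y}|y-y'|^{-1}\one(|y-y'|\le\sqrt d)$. The Mecke formula, \eqref{adm} and the local integrability of $|y|^{-1}$ show that both sums have finite mean per unit volume. By the ergodic theorem, the expression in parentheses divided by $R^d$ converges in probability to a finite constant. This proves \eqref{EL}.
\end{proof}

\subsection{Self-averaging}

Assume (a) or (b) of Theorem \ref{thm:criterion}. Write $\X_0:=\CC(\P_{W_n})$. For a tuple $\zeta\in(\R^d)^k$, $k\ge1$, define
\[
\Psi(\zeta):=\Lambda^{-d}\int_{Q_\Lambda(x)}\E\big[L(\X_0\cup(\zeta+a))-L(\X_0)\mid\G_{x,R}\big]\,da .
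\]
This random function is $2$-Lipschitz in each entry of $\zeta$, and it is unchanged when an entry is repeated.

We say that such a quantity \emph{settles} if it converges in $L^1$ to a constant as $\Lambda\to\infty$, uniformly in $R\ge5\Lambda$ and in $n$, $x$ with $Q_R(x)\subseteq W_n$. Linear combinations of quantities which settle also settle. So does any quantity which can be approximated by them arbitrarily well in $L^1$, uniformly for large $\Lambda$. All error terms below are uniform in $R$, $n$ and $x$.

\begin{lemm}\label{lem:force} (differentiability determines the mean forces)
Let $k\ge2$ and let $h\in C_c^\infty((\R^d)^k)$ have integral zero. Then $\int h\,\Psi$ settles.
\end{lemm}

\begin{proof}
Since $h$ has integral zero, $h=-\operatorname{div}g$ for a smooth compactly supported vector field $g=(g_1,\dots,g_k)$, with each $g_i$ taking values in $\R^d$.

\medskip
\noindent\textbf{Step 1.} We define a displacement $\delta_y$ for each city $y$. We denote by $\beta_t$ the constant given by Lemma \ref{lem:LLN} for the cities $y+t\delta_y$.

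In case (a), take an open ball $O$ containing the support of $g$, and $\kappa>0$ with $\QQ\ge\kappa\one_O\,dm$. Write $\P$ as the union of two independent Poisson processes, the first of which, $\P'$, has mark measure $\kappa\one_O\,dm$. Give the $i$th city of a point $(a,m)\in\P'$ the displacement $g_i(m)/\kappa$, and give all other cities displacement zero. For small $t$ the map $m\mapsto m+tg(m)/\kappa$ is a diffeomorphism of $O$. It transforms the density $\kappa$ into $\kappa+th+O(t^2)$. By \eqref{lip} with $\QQ_0=\QQ/2$, we get $\beta_t=\beta(\QQ+th\,dm)+O(t^2)$.

In case (b), put
\[
\delta_y:=\sum_{\by}\sum_{i=1}^k\one(y_i=y)\int_{\R^d}g_i(\by-a)\,da ,
\]
where $\by$ runs over $k$-tuples of distinct points of $\P$. This has the form \eqref{displ}.

In both cases $\beta_t$ has a derivative $\beta'$ at $t=0$, by hypothesis. Also $\sum_y|\delta_y|^2/\rho_y$ has finite mean per unit volume. In case (a) this follows from the proof of Lemma \ref{lem:elastic}, as $\delta_y$ is bounded. In case (b) it follows from H\"older's inequality, since at a typical point $\delta_y$ has all moments and $\rho_y^{-1}$ has a moment of order $3/2$.

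\medskip
\noindent\textbf{Step 2.} Put $Q:=Q_\Lambda(x)$. Let $\X_t^{\rm in}$ consist of the cities of $\P_Q$ displaced by $t\delta_y$. Let $\X^{\rm out}:=\CC(\P_{W_n\setminus Q})$ and $\X_t:=\X_t^{\rm in}\cup\X^{\rm out}$. We claim that for fixed $t$,
\begin{equation}\label{localenergy}
\E\big|L(\X_t)-L(\X_0)-\Lambda^d(\beta_t-\beta_0)\big|=o(\Lambda^d).
\end{equation}
By Lemma \ref{lem:LLN}, it suffices to show that $\E|L(\X_t)-L(\X_t^{\rm in})-L(\X^{\rm out})|=o(\Lambda^d)$ for each $t$.

Fix $\theta\in(0,1]$ and put $Q^+:=Q_{(1+\theta)\Lambda}(x)$. Let $M$ be the sum of $\Lambda$, the largest distance from $x$ to a city of $\X_t^{\rm in}$, and the distance in \eqref{far} with $\ell=\Lambda$. Then $\|M\|_d\le C\Lambda$. By \eqref{basic} and monotonicity,
\begin{align*}
L(\X_t)&\le L(\X_t^{\rm in})+L(\X^{\rm out})+CM,\\
L(\X_t^{\rm in})+L(\X^{\rm out})&\le L(\X_t\cap Q)+L(\X_t\setminus Q^+)+CM(1+\nu^\alpha),
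\end{align*}
where $\nu:=\#(\X_t^{\rm in}\setminus Q)+\#(\X^{\rm out}\cap Q^+)$. We have $\E\nu\le C\theta\Lambda^d+C\Lambda^{d-1}$. So by H\"older's inequality,
\[
\E[M\nu^\alpha]\le\|M\|_d\,(\E\nu)^\alpha\le C\theta^\alpha\Lambda^d+o(\Lambda^d).
\]
By Lemma \ref{lem:cut}(ii), $L(\X_t\cap Q)+L(\X_t\setminus Q^+)$ exceeds $L(\X_t)$ by at most a quantity of mean $C\theta^{-1}\Lambda^{1+d\alpha^2}=o(\Lambda^d)$. Since $\theta$ is arbitrary, \eqref{localenergy} follows.

\medskip
\noindent\textbf{Step 3.} By \eqref{second} and \eqref{bumps}, there are random variables $X$ and $V\ge0$, with $\E V\le C$, such that
\begin{equation}\label{parabola}
\Lambda^{-d}\big(L(\X_t)-L(\X_0)\big)\le tX+t^2V\qquad\text{for all }t .
\end{equation}
Use this at $t$ and at $-t$, with $t>0$, together with \eqref{localenergy}. Up to errors which vanish in $L^1$ as $\Lambda\to\infty$,
\[
\frac{\beta_t-\beta_0}{t}-tV\le X\le\frac{\beta_0-\beta_{-t}}{t}+tV .
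\]
Letting first $\Lambda\to\infty$ and then $t\to0$ shows that $X$ settles, with limit $\beta'$. Hence so does $\E[X\mid\G_{x,R}]$.

\medskip
\noindent\textbf{Step 4.} It remains to identify this conditional expectation. The length $L$ is a Lipschitz function of the positions of the cities. In case (a) the cities of $\P'_Q$ have a joint density given their number and the other cities. In case (b) the same is true of the points of $\P_Q$. By Rademacher's theorem $L$ is almost surely differentiable in these positions. Since \eqref{parabola} is an equality at $t=0$, it follows that
\[
X=\Lambda^{-d}\sum_{y\in\CC(\P_Q)}\delta_y\cdot\nabla_yL .
\]
In case (a) the Mecke formula for $\P'_Q$ gives
\begin{equation}\label{mecke}
\E[X\mid\G_{x,R}]=\Lambda^{-d}\int_Q\E\Big[\int g(\zeta)\cdot\nabla_\zeta L(\X_0\cup(\zeta+a))\,d\zeta\ \Big|\ \G_{x,R}\Big]da=\int h\,\Psi ,
\end{equation}
where the last step is an integration by parts.

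In case (b), since $|\nabla_yL|\le2$ and $g$ has compact support, $X$ differs by $O(1/\Lambda)$ in $L^1$ from
\[
\Lambda^{-d}\int_Q\sum_\by\sum_ig_i(\by-a)\cdot\nabla_{y_i}L\,da .
\]
For large $\Lambda$ only tuples in $Q_R(x)$ contribute. The multivariate Mecke formula then gives \eqref{mecke} with this variable in place of $X$.
\end{proof}

\begin{prop}\label{prop:SA} (self-averaging of tours and Steiner trees)
For every $\zeta$, $\Psi(\zeta)$ settles to a limit $\psi(\zeta)$. The function $\psi$ is continuous on each $(\R^d)^k$, translation invariant and not identically zero. The family $(H_n)$ is self-averaging, with $\varphi(\bz)=\psi(\CC(\bz))$.
\end{prop}

\begin{proof}
\textbf{Step 1.} Let $\zeta$ and $\zeta'$ be non-empty tuples. By repeating entries we may assume that they have the same length $k\ge2$. Take $h$ to be the difference of two smooth probability densities concentrated near $\zeta$ and near $\zeta'$. Lemma \ref{lem:force} and the Lipschitz property show that $\Psi(\zeta)-\Psi(\zeta')$ settles.

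\medskip
\noindent\textbf{Step 2.} We show that $\Psi(0)$, the cost of a single city, settles. Put $G_a:=L(\X_0\cup\{a\})-L(\X_0)$ for $a\in Q_\Lambda(x)$. Let $r\le\Lambda$. The first term of the isometry in \eqref{chaos}, applied conditionally on $\G_{x,R}$, gives
\[
\int_{Q_r\times\MM_0}\E\big(\E[D_{z+a}G_a\mid\G_{x,R}]\big)^2\,dz\le\E G_a^2\le C .
\]
The average of $\E[D_{z+a}G_a\mid\G_{x,R}]$ over $a\in Q_\Lambda(x)$ equals
\[
\Psi(\{0\}\cup\CC(z))-\Psi(\CC(z))-\Psi(0).
\]
Hence $\Psi(0)$ is within $Cr^{-d/2}$, in $L^1$, of the average of $\Psi(\{0\}\cup\CC(z))-\Psi(\CC(z))$ over $z\in Q_r\times\MM_0$. For fixed $r$ this average settles, by Step 1 and bounded convergence. As $r$ is arbitrary, $\Psi(0)$ settles. By Step 1, so does every $\Psi(\zeta)$.

The limit $\psi$ inherits the Lipschitz property, and it depends only on the set of entries of $\zeta$. It is translation invariant, because translating $\zeta$ by a fixed vector changes $\Psi(\zeta)$ by $O(1/\Lambda)$ in $L^1$. By \eqref{insert}, $\varphi(\bz)=\psi(\CC(\bz))$ is a cost function. The points $x\in W_n$ with $Q_R(x)\not\subseteq W_n$ have volume $o(n)$. So \eqref{SA} follows by dominated convergence in $\bz$.

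\medskip
\noindent\textbf{Step 3.} Let $\zeta$ be a regular grid of $j^d$ points in $Q_1$, so that $L(\zeta)\ge j^{d-1}/C$ for $j\ge2$. By Lemma \ref{lem:cut}(ii) with $\ell=\theta=1$,
\[
\E L(\X_0\cup(\zeta+a))\ge L(\zeta)+\E L(\X_0\setminus Q_2(a))-Cj^{d\alpha^2}.
\]
By \eqref{basic} and \eqref{far}, $\E[L(\X_0)-L(\X_0\setminus Q_2(a))]\le C$. Since $d\alpha^2<d-1$, we get $\psi(\zeta)>0$ for large $j$.
\end{proof}

\subsection{Proofs of the results of Section \ref{sec:main}}

\begin{proof}[Proof of Theorem \ref{thm:criterion}]
By \eqref{insert}, Lemma \ref{lem:elastic} and Proposition \ref{prop:SA}, Theorem \ref{thm:elastic} applies. So $(H_n)$ localizes in mean and \eqref{CLT} holds.

Suppose that $\sigma^2=0$. By \eqref{sigma} every $\varphi_k$ vanishes almost everywhere, and hence so does $\varphi$. It follows that $\psi=0$ Lebesgue almost everywhere. In case (a) this is seen by inserting a single cluster and using richness, and in case (b) by inserting $k$ points. By continuity $\psi\equiv0$, which contradicts Proposition \ref{prop:SA}.
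\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:generic}]
Every $\QQ_s$ is admissible. It is also rich, because the open sets $\{h_i>0\}$ cover each closed ball. By \eqref{lip}, $\beta(\QQ_s)$ is a Lipschitz function of $(s_1,\dots,s_j)$ when the other coordinates are fixed. By the theorems of Rademacher and Fubini, for almost every $s$ it is differentiable in $(s_1,\dots,s_j)$ for all $j$. Fix such an $s$.

Then $t\mapsto\beta(\QQ_s+th'\,dm)$ is differentiable at $0$ for every $h'$ in the linear span of the $h_i$. Let $h$ be smooth with compact support. For small $|t|$, both $\QQ_s+th\,dm$ and $\QQ_s+th'\,dm$ dominate $\QQ_0$. So by \eqref{lip} the difference quotients in the directions $h$ and $h'$ differ by at most $C(\QQ_0)\int|m|^2|h-h'|\,dm$. This can be made arbitrarily small. Hence the derivative in the direction $h$ exists, and Theorem \ref{thm:criterion}(a) applies.
\end{proof}

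\begin{proof}[Proof of Corollary \ref{cor:tours}]
Fix $\gamma$ and let $c$ be the common limit. For a tour $\pi$ of $\P_{W_n}$, let $\ell_\pi(t)$ be the length of the tour which visits the points $y+t\delta_y$ in the same order. The function $\ell_\pi$ is convex, its Lipschitz constant is at most $2\sum_y|\delta_y|$, and $\ell_\pi'(0)=\sum_y\delta_y\cdot e_y(\pi)$. Expanding each edge to second order gives
\[
\ell_\pi(t)\le\ell_\pi(0)+t\ell_\pi'(0)+Ct^2\sum_y|\delta_y|^2/\rho_y .
\]
Taking $\pi$ optimal at $t=0$, we obtain $\beta_\gamma(t)\le\beta_\gamma(0)+ct+Ct^2$.

Now let $\pi^t$ be optimal for the displaced points. By convexity,
\[
\ell_{\pi^t}(t)-H_n\ge\ell_{\pi^t}(t)-\ell_{\pi^t}(0)\ge t\,\ell_{\pi^t}'(0).
\]
By the Lipschitz bound, $\E\ell_{\pi^t}(0)\le\E H_n+C|t|n$. So the tours $\pi^{t_n}$ are asymptotically optimal whenever $t_n\to0$. The hypothesis and a diagonal argument give
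\[
\lim_{t\to0}\limsup_{n\to\infty}\big|n^{-1}\E\ell_{\pi^t}'(0)-c\big|=0 .
\]
Therefore $\beta_\gamma(t)\ge\beta_\gamma(0)+ct-o(|t|)$. Thus $\beta_\gamma$ is differentiable at $0$, and Theorem \ref{thm:criterion}(b) applies.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AW} M. Aizenman and J. Wehr. Rounding effects of quenched randomness on first-order phase transitions. \emph{Comm. Math. Phys.} 130 (1990), 489--528.

\bibitem{BHH} J. Beardwood, J. H. Halton and J. M. Hammersley. The shortest path through many points. \emph{Proc. Cambridge Philos. Soc.} 55 (1959), 299--327.

\bibitem{BYY} B. B{\l}aszczyszyn, D. Yogeshwaran and J. E. Yukich. Limit theory for Lipschitz-localized statistics in random geometric models. arXiv:2605.28430 (2026).

\bibitem{Ch14} S. Chatterjee. A short survey of Stein's method. \emph{Proceedings of the International Congress of Mathematicians, Seoul 2014}, Vol. IV, 1--24.

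\bibitem{Ch18} S. Chatterjee. On the decay of correlations in the random field Ising model. \emph{Comm. Math. Phys.} 362 (2018), 253--267.

\bibitem{DHP} P. Dario, M. Harel and R. Peled. Quantitative disorder effects in low-dimensional spin systems. arXiv:2101.01711 (2021).

\bibitem{Few} L. Few. The shortest path and the shortest road through $n$ points. \emph{Mathematika} 2 (1955), 141--144.

\bibitem{FP} J. Fr\"ohlich and C. Pfister. On the absence of spontaneous symmetry breaking and of crystalline ordering in two-dimensional systems. \emph{Comm. Math. Phys.} 81 (1981), 277--298.

\bibitem{Israel} R. B. Israel. \emph{Convexity in the Theory of Lattice Gases}. Princeton University Press, 1979.

\bibitem{KL} H. Kesten and S. Lee. The central limit theorem for weighted minimal spanning trees on random points. \emph{Ann. Appl. Probab.} 6 (1996), 495--527.

\bibitem{LRPY} R. Lachi\`eze-Rey, G. Peccati and X. Yang. Quantitative two-scale stabilization on the Poisson space. \emph{Ann. Appl. Probab.} 32 (2022), 3085--3145.

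\bibitem{LPS} G. Last, G. Peccati and M. Schulte. Normal approximation on Poisson spaces: Mehler's formula, second order Poincar\'e inequalities and stabilization. \emph{Probab. Theory Related Fields} 165 (2016), 667--723.

\bibitem{LP} G. Last and M. Penrose. \emph{Lectures on the Poisson Process}. Cambridge University Press, 2017.

\bibitem{PY01} M. D. Penrose and J. E. Yukich. Central limit theorems for some graphs in computational geometry. \emph{Ann. Appl. Probab.} 11 (2001), 1005--1041.

\bibitem{Ross} N. Ross. Fundamentals of Stein's method. \emph{Probab. Surv.} 8 (2011), 210--293.

\bibitem{Steele} J. M. Steele. \emph{Probability Theory and Combinatorial Optimization}. SIAM, 1997.

\bibitem{Su} Z.-Y. Su. A boundary comparison method for Gaussian fluctuations in planar Euclidean optimization. arXiv:2611.31241 (2026).

\bibitem{TY} T. Trauthwein and J. E. Yukich. Second-order Poincar\'e inequalities and localization on the Poisson space. arXiv:2605.23292 (2026).

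\bibitem{Trinh} K. D. Trinh. On central limit theorems in stochastic geometry for add-one cost stabilizing functionals. \emph{Electron. Commun. Probab.} 24 (2019).

\bibitem{Yukich} J. E. Yukich. \emph{Probability Theory of Classical Euclidean Optimization Problems}. Lecture Notes in Mathematics 1675, Springer, 1998.

\end{thebibliography}

\end{document}
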